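\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\wM}{\widetilde M}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\hN}{\widehat N}

\title[Closing flats in smooth manifolds]{Closing flats in smooth manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the flat closing problem for Riemannian metrics that are smooth but need not be analytic. Let $M$ be a closed $n$-manifold with a $C^\infty$ metric of nonpositive curvature. Suppose that its universal cover contains a flat of dimension $k$, where $n/2<k<n$. We prove that there is a closed flat of dimension $2k-n+1$. In particular, $\pi_1(M)$ contains $\Z^2$. For smooth metrics this was known in codimension one. We also prove closing theorems, in any codimension, for flats and geodesics along which the Ricci curvature vanishes.
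\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a closed connected $n$-manifold with a $C^\infty$ metric of nonpositive sectional curvature, $\wM$ is its universal cover, and $\Gamma\cong\pi_1(M)$ is the deck group. A \emph{$k$-flat} is a totally geodesic isometric copy of $\R^k$ in $\wM$. It is \emph{closed} if its stabilizer in $\Gamma$ acts on it cocompactly. A geodesic $\gamma$ is \emph{flat} if $\Ric(\gamma',\gamma')\equiv0$, that is, if all planes containing $\gamma'$ have zero curvature.

Flat geodesics and flats are obstructions to hyperbolicity, and a recurring question is whether they are always accounted for by closed ones. On surfaces, this is the question of Katok and Burns whether all flat geodesics are closed (cf.\ \cite{BM,RHW}). Cao and Xavier \cite{CX} proved that flat strips are closed; see also \cite{CS}. Wu \cite{Wu}, and Wu, Liu and Wang \cite{WLW} for surfaces without focal points, closed all flat geodesics when $\{K<0\}$ has finitely many components, and deduced that the geodesic flow is ergodic. For nonpositively curved surfaces of higher genus, ergodicity has since been proved without that hypothesis by F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RHW}, by a method which bypasses closing. In higher dimensions the closing question takes the following classical form.

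\begin{problem}[Flat closing, cf.\ \cite{Yau,Gr2}]\label{problem}
If $\wM$ contains a $k$-flat, must it contain a closed $k$-flat? If $k\geq2$, must $\Gamma$ at least contain $\Z^2$?
\end{problem}

By the theorems of Bieberbach and the flat torus theorem, a closed $k$-flat exists if and only if $\Gamma$ contains $\Z^k$. Since $\wM$ contains a $2$-flat exactly when $\Gamma$ is not Gromov hyperbolic, the second question asks whether $\Z^2$ is the only obstruction to hyperbolicity. For singular CAT(0) spaces Martelli \cite{Mt} has answered it in the negative. For Riemannian manifolds the two basic positive results are the following.

\begin{theorem}[Schroeder \cite{Sch}, Bangert--Schroeder \cite{BS}]\label{known}
Suppose that $\wM$ contains a $k$-flat. If $k=n-1$, or if $g$ is real analytic, then $\wM$ contains a closed $k$-flat.
\end{theorem}

The first case rests on the fact that a hypersurface separates $\wM$, and the second on the analytic structure of the set of flats. For a smooth metric, flats of higher codimension may form a Cantor set which separates nothing. To our knowledge, no closing theorem was available for them without further assumptions on the geometry. Our main result gives one for all flats of more than half the dimension.

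\begin{theorem}\label{Main}
Suppose that $\wM$ contains a $k$-flat with $n/2<k<n$. Then $\wM$ contains a closed flat of dimension $2k-n+1$. In particular, $\Gamma$ contains $\Z^2$.
\end{theorem}

The case $k=n-1$ is Schroeder's theorem. Equivalently, if $M$ is not flat and $a$ is the largest rank of an abelian subgroup of $\Gamma$, then the largest dimension $k$ of a flat satisfies
\[a\leq k\leq\frac{n+a-1}2 .\]
Both inequalities are equalities for the product of a torus and a hyperbolic surface.

The restriction on the dimension can be traded for a condition on the curvature along the flat itself.

\begin{theorem}\label{Ricci}
Suppose that a $k$-flat carries a parallel field of tangent $q$-planes on which the Ricci curvature of $\wM$ vanishes. Then $\Gamma$ contains $\Z^{\min(k,q+1)}$. In particular, if $q\geq k-1$, there is a closed $k$-flat.
\end{theorem}

A closed $k$-flat was obtained in \cite{CLMT} when the curvature vanishes on a uniform neighborhood of the flat. For flat geodesics we prove the following. Recall that a geodesic is \emph{uniformly recurrent} if its orbit closure in $SM$ is minimal, and that every orbit closure contains such a geodesic.

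\begin{theorem}\label{geodesic}
If $\Gamma$ does not contain $\Z^2$, then every uniformly recurrent flat geodesic is parallel in $\wM$ to a lift of a closed geodesic.
\end{theorem}

We do not settle Problem \ref{problem} in full. Theorem \ref{Main} says nothing for $k\leq n/2$, and it gives less than $\Z^k$ in codimension at least two. Multiplying $M$ by a large torus shows that a closed $k$-flat for all $k>n/2$ would already be the whole problem. The borderline $k=n/2$ includes the compact irreducible quotients of $(\mathbb H^2)^k$. There closed flats exist, but whether every minimal set of flats is closed is a case of a conjecture of Margulis \cite{Mg}.

The proof has three steps.
\begin{itemize}
\item A minimal set $\Lambda$ of flats lies in a smooth manifold on which every identity valid on $\Lambda$ holds to infinite order. This is our substitute for analyticity. It yields at least $2k-n$ directions along which nearby flats separate only by a linear drift.
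\item When two almost flat tubes drift across each other, their union contains a wider tube. A tube of width $\delta$ can be widened only $O(\log(1/\delta))$ times, whereas our estimates hold for lengths $\delta^{-\beta}$ with $\beta$ arbitrary. Hence there are only $T^{o(1)}$ different patches of size $T$ in those directions.
\item So few patches force many almost periods, and these commute.
\end{itemize}
The widening is a quantitative form of the argument of Cao and Xavier, as used in \cite{CS,WLW,CLMT}; a similar idea appears for billiards in \cite{GKT}. The tangent spaces of closed sets that we use go back to Glaeser \cite{Gl}; see also \cite{BMP}. Infinite order vanishing of the curvature is used for the ergodicity problem in \cite{LL}. The study of Jacobi fields tangent to a family of flats is inspired by \cite{BS}, and the last step is the commutator argument of Bieberbach and Gromov \cite{Gr1}.

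Section \ref{s2} collects background material. Section \ref{s3} describes the infinitesimal structure of a minimal set of flats, and Section \ref{s4} contains the counting argument. The three theorems are proved in Section \ref{s5}.

\section{Preliminaries on manifolds of nonpositive curvature}\label{s2}

\subsection{Jacobi fields}
We use the convention $R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}$. The symmetric operator $R(\cdot,b)b$ is negative semidefinite, so
\begin{equation}\label{semi}
\langle R(a,b)b,a\rangle=0\quad\Longrightarrow\quad R(a,b)b=R(b,a)a=0 .
\end{equation}
The length of a Jacobi field is a convex function, and a Jacobi field of constant length is parallel. The next lemma is standard (cf.\ \cite{FM}).

\begin{lemma}\label{zero}
Let $\mu$ be a probability measure on $SM$ invariant under the geodesic flow. For $\mu$-almost every $v$, each Jacobi field $J$ along $\gamma_v$ which grows subexponentially in both time directions satisfies $R(J,\gamma_v')\gamma_v'=0$.
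\end{lemma}

\begin{proof}
The Jacobi fields bounded for $t\geq0$ form an invariant bundle of rank $n$. They satisfy $J'=UJ$, with $U$ bounded, symmetric and negative semidefinite. On the part of this bundle with exponent zero, the logarithmic derivative of the volume is the trace of the restriction of the quadratic form $U$. This trace is nonpositive and has mean zero, so it vanishes almost everywhere. Hence that part consists of the parallel Jacobi fields. Let $p$ be its dimension.

There are then exactly $n-p$ negative exponents. Since the cocycle is symplectic, the Oseledets space of exponent zero has dimension $2p$. It therefore consists of the fields $J_0+tJ_1$, where $J_0$ and $J_1$ are parallel Jacobi fields.
\end{proof}

\begin{lemma}\label{algebra}
Let $W\subset T_pM$ be a subspace and suppose that $R(J,u)u=0$ for all $J\in W$. Then for $J,J'\in W$,
\[R(J,J')u=-2R(u,J)J'\qquad\text{and}\qquad R(J,J')u\perp W .\]
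\end{lemma}

\begin{proof}
By \eqref{semi} and polarization, $R(u,J)J'$ is skew in $J,J'$. The Bianchi identity now gives the first formula. That formula shows that $\langle R(J,J')u,J''\rangle$ is alternating on $W$. Its cyclic sum vanishes by the Bianchi identity, so it is zero.
\end{proof}

\subsection{Universal cover}
We use the following facts from \cite[Chapters II.2 and II.7]{BH}. Two flats are \emph{parallel} if their Hausdorff distance is finite. The union of the flats parallel to a given $j$-flat is a closed convex set, isometric to a product $\R^j\times Q$.

If $A\cong\Z^j$ is a subgroup of $\Gamma$, let $\Min(A)$ be the set where all its elements attain their minimal displacement. By the flat torus theorem, $\Min(A)$ is a nonempty convex product $\R^j\times Q'$. The group $A$ acts as a lattice of translations on $\R^j$ and trivially on $Q'$.

Finally, $\Gamma$ is torsion free and its solvable subgroups are virtually abelian. Its nilpotent subgroups are therefore abelian.

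\begin{lemma}\label{bounded}
Suppose that $\Gamma$ does not contain $\Z^{j+1}$. Let $A\cong\Z^j$ be a subgroup which translates a $j$-flat $F_A$. There is $D_0$ such that the $D_0$-neighborhood of $F_A$ contains
\begin{enumerate}
\item $\Min(A')$, for every subgroup $A'\subset A$ of finite index;
\item every flat $\gamma F_A$, $\gamma\in\Gamma$, which is parallel to $F_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first a single $A'$, with centralizer $C(A')$. If $\gamma$ moves a point of $\Min(A')$ into a fixed compact fundamental set, then it conjugates the generators of $A'$ into a fixed finite set. Such $\gamma$ lie in finitely many cosets of $C(A')$. Hence $C(A')$ acts cocompactly on $\Min(A')=\R^j\times Q'$, and $C(A')/A'$ acts properly and cocompactly on $Q'$. An infinite group acting properly and cocompactly on a CAT(0) space has an element of infinite order \cite[Theorem 11]{Sw}. Here such an element would give $\Z^{j+1}\subset\Gamma$. So $Q'$ is bounded.

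All the sets $\Min(A')$ lie in the parallel set $\R^j\times Q$ of $F_A$. The group $A$ fixes a point of $Q$, and its action on $Q$ is determined by the derivative at that point. Its closure in the isometry group of $Q$ is thus a compact abelian Lie group $\mathbb T$. Let $A_0\subset A$ be the preimage of the identity component. A point of $Q$ fixed by some $A'$ is fixed by that component. So $\Min(A')\subset\Min(A_0)$, which proves (1).

Let $\gamma F_A$ be parallel to $F_A$ and let $a'\in\gamma A\gamma^{-1}$. Then $a'$ preserves $\R^j\times Q$ and translates the first factor. For $a\in A$, choose $l_i\to\infty$ with $a^{l_i}\to1$ in $\mathbb T$. The commutators $[a^{l_i},a']$ tend to the identity on $\R^j\times Q$, so they are eventually trivial. Thus $a'$ commutes with a subgroup of finite index in $A$. As there is no $\Z^{j+1}$, a nonzero power of $a'$ lies in $A$. It follows that $A\cap\gamma A\gamma^{-1}$ has finite index in $A$. This subgroup translates $\gamma F_A$, so (2) follows from (1).
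\end{proof}

\section{Minimal sets of flats}\label{s3}

Let $\pi:\mathcal F_k\to M$ be the bundle of orthonormal $k$-frames, viewed as linear isometries $x:\R^k\to T_pM$. For $w\in\R^k$, let $X_w$ be the horizontal lift of $x(w)$, and let $x\mapsto w\cdot x$ be its time one map. The frames tangent to flats form a compact set, on which these maps define an action of $\R^k$. We often write $w$ for $x(w)$.

Fix a minimal set $\Lambda_0$ of frames tangent to $k_0$-flats. For $k\geq k_0$, call a frame $x$ tangent to a $k$-flat \emph{admissible} if the first $k_0$ vectors of $w\cdot x$ form an element of $\Lambda_0$ for every $w\in\R^k$. This condition is closed and invariant. \emph{From now on, $k$ is the largest integer for which admissible frames exist, and $\Lambda\subset\mathcal F_k$ is a minimal set of admissible frames.} By minimality, an invariant semicontinuous integer valued function on $\Lambda$ is constant.

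\subsection{The tangent bundle of a minimal set}
For $x\in\Lambda$ put
\[\cT_x=\{\zeta\in T_x\mathcal F_k:\ d\psi(\zeta)=0\text{ for every smooth function $\psi$ vanishing on }\Lambda\}.\]
These spaces are invariant. Their dimension is upper semicontinuous, hence constant.

Below we extend several subbundles from $\Lambda$ to a neighborhood. This is possible whenever it is possible locally: one patches the local orthogonal projections by a partition of unity and takes a spectral projection.

\begin{lemma}\label{hull}
There is a smooth submanifold $N\subset\mathcal F_k$ containing $\Lambda$ such that $T_xN=\cT_x$ for $x\in\Lambda$. A smooth function on $N$ which vanishes on $\Lambda$ vanishes there to infinite order.
\end{lemma}

\begin{proof}
Near a point of $\Lambda$, the bundle $\cT$ is the common kernel of the independent differentials of finitely many functions vanishing on $\Lambda$. So $\cT^\perp$ extends to a smooth bundle near $\Lambda$. This bundle has local sections which vanish on $\Lambda$, and whose derivative at points of $\Lambda$ is the projection onto $\cT^\perp$. A partition of unity gives a global section with these properties. Let $N$ be its zero set in a small neighborhood of $\Lambda$.

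If a function on $N$ vanishes on $\Lambda$, then by the definition of $\cT$ so does its derivative along any vector field on $N$. The last assertion follows by induction.
\end{proof}

Thus \emph{an identity between smooth tensors on $N$ which holds at the points of $\Lambda$ may be differentiated along $\cT$ any number of times}. We use this without further comment. In particular we regard $X_w$ as a vector field on $N$, by projecting it to $TN$. This does not change its jets along $N$ at points of $\Lambda$.

A vector $\zeta\in\cT_x$ is determined by $J_\zeta=d\pi(\zeta)$ and the linear map $S_\zeta=\nabla_\zeta x:\R^k\to T_pM$. Put $W_x=\{J_\zeta:\zeta\in\cT_x\}$. Let $\zeta(w)$ be the image of $\zeta$ under the derivative of $x\mapsto w\cdot x$. This defines a cocycle over the action, because smooth maps which agree on $\Lambda$ have the same derivative on $\cT$.

The vectors $J(w)=J_{\zeta(w)}$ form a field along the flat, and it is a Jacobi field along every line. Along the flat,
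\begin{equation}\label{jac}
\nabla_wJ=S_\zeta(w),\qquad \nabla_{w'}S_\zeta(w)=R(w',J)w .
\end{equation}
The function $|J|$ is convex on $\R^k$, and $|J(0)|\leq|\zeta|\leq C\max_{|w|\leq1}|J(w)|$.

\subsection{Neutral directions}
Fix an ergodic invariant probability measure $\mu$ on $\Lambda$. It has full support. The multiplicative ergodic theorem for abelian actions (see \cite{BRW}) gives finitely many linear functionals $\chi$ on $\R^k$ and a measurable invariant splitting $\cT=\bigoplus\cT^\chi$ such that
\[\log|\zeta(w)|=\chi(w)+o(|w|)\qquad(|w|\to\infty)\]
for almost every $x$ and all nonzero $\zeta\in\cT^\chi_x$. Define the \emph{neutral subspace} by
\[V=\bigcap_\chi\ker\chi\subset\R^k,\qquad j=\dim V .\]

\begin{proposition}\label{neutral}
The following statements hold.
\begin{enumerate}
\item For almost every $x$, if $\chi\neq0$ and $0\neq\zeta\in\cT_x^\chi$, then $J(0)\neq0$, the field $J$ is parallel in the directions of $\ker\chi$, and $J\to0$ along every ray on which $\chi$ decreases.
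\item $j\geq2k-n$.
\item $R(J,u)u=0$ for all $x\in\Lambda$, $u\in V$ and $J\in W_x$.
\item If $\Ric(x(u),x(u))=0$ for all $x\in\Lambda$, then $u\in V$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The decay is clear. By convexity $|J|$ is nonincreasing in each direction $w$ with $\chi(w)<0$, and by continuity also when $\chi(w)=0$. So $|J|$ is constant, and $J$ is parallel, in the directions of $\ker\chi$. If $J(0)=0$, then $J$ vanishes on a half-space, which forces $\zeta=0$.

(2) Choose linearly independent $\chi_1,\dots,\chi_{k-j}$ and corresponding fields $J_i$ as in (1). Suppose that $w+\sum c_iJ_i$ vanishes at $0$, where $w\in\R^k$. Choose $u_i$ with $\chi_l(u_i)=-\delta_{il}$. Along the ray $tu_i$ this Jacobi field is bounded, so it vanishes identically. All its terms other than $c_iJ_i$ are parallel there. Hence $c_iJ_i$ is parallel and tends to $0$, and $c_i=0$. Thus the vectors $J_i(0)$ are independent modulo $x(\R^k)$, and $k+(k-j)\leq n$.

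(3) For a unit vector $u\in V$, apply Lemma \ref{zero} to the image of $\mu$ under $x\mapsto x(u)$. This gives the identity almost everywhere, and hence everywhere by continuity.

(4) Jacobi fields along lines of direction $u$ grow at most linearly. So does $\zeta(tu)$ as $t\to\pm\infty$, and therefore every $\chi$ vanishes on $u$.
\end{proof}

Until Section \ref{s5} we assume that $j\geq1$.

\subsection{Slopes}
For $u\in V$, the field $J$ is affine along lines of direction $u$. We call its derivative $S_\zeta(u)$ a \emph{slope}.

Let $P_x\subset W_x$ consist of the vectors $e=J_\xi$, $\xi\in\cT_x$, whose field is parallel along the whole flat. In that case $\xi$ is the horizontal lift of $e$, and we denote it by $\hat e$. The spaces $P_x$ contain $x(\R^k)$, are parallel along each flat, and form a closed subset of $\pi^*TM|_\Lambda$.

\begin{lemma}\label{slope}
Let $\zeta\in\cT_x$ and $u\in V$. Then $e=S_\zeta(u)$ lies in $P_x$, the field $\nabla_uJ$ is parallel along the whole flat, and $R(u,J)w=0$ for all $w\in\R^k$. In particular,
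\begin{equation}\label{shear}
\zeta(tu)=t\,\hat e(tu)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Apply Poincar\'e recurrence in the bundle of full frames. For almost every $x$ there are $t_i\to\infty$ such that $(t_iu)\cdot x\to x$ and the corresponding parallel transports tend to the identity. The vector $\zeta(t_iu)/t_i$ has the field $w\mapsto J(w+t_iu)/t_i$, which is locally bounded uniformly in $i$. So a subsequence converges to some $\xi\in\cT_x$, and $J_\xi=S_\zeta(u)$.

The field of $\xi$ has length $\lim_{t\to\infty}|J(w+tu)|/t$ at $w$. This does not depend on $w$, since $|J|$ is convex. So the field is parallel and $S_\zeta(u)\in P_x$. By continuity this holds for all $x$.

Now $\nabla_uJ$ takes values in the parallel family $P$, so $\nabla_w\nabla_uJ\in P_x\subset W_x$. By \eqref{jac} this vector equals $R(w,J)u$, which is orthogonal to $W_x$ by Lemma \ref{algebra}. Hence it vanishes, and so does $R(u,J)w$ by the same lemma. By \eqref{jac} again, $S_\zeta$ is parallel in the direction $u$. This gives \eqref{shear}.
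\end{proof}

Put
\[E_x=x(V)+\operatorname{span}\{S_\zeta(u):\zeta\in\cT_x,\ u\in V\}\subset P_x .\]
These spaces are parallel along flats. Their dimension is lower semicontinuous, hence a constant $j+m$. Write $E=x(V)\oplus L$ orthogonally, and extend $L$ to a smooth bundle over $N$ orthogonal to $x(V)$. For a section $e$ of $E$, let $\II_\zeta e$ be the component of $\nabla_\zeta e$ orthogonal to $E$.

\begin{proposition}\label{E}
At every point of $\Lambda$ the following hold.
\begin{enumerate}
\item $E_x\cap x(\R^k)=x(V)$.
\item $\II_{\hat e}=0$ and $R(e,J)u=R(u,J)e=0$, for $e\in E_x$, $u\in V$ and $J\in W_x$.
\item $R(a,b)c=0$ for all $a,b,c\in E_x+x(\R^k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $u\in V$, the section $x(u)$ has derivative $S_\zeta(u)\in E$. In particular $\II_\zeta u=0$. Compute $R(J_\zeta,J_{\zeta'})u$ as a commutator of derivatives of this section. By Lemma \ref{algebra} the result is orthogonal to $W_x\supset E_x$, so
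\begin{equation}\label{codazzi}
R(J_\zeta,J_{\zeta'})u=\II_\zeta S_{\zeta'}(u)-\II_{\zeta'}S_\zeta(u),\qquad\text{and this vector is orthogonal to }W_x .
\end{equation}

(1) The intersection has constant dimension by minimality, so it suffices to consider a typical $x$. Let $x(w)\in E_x$, and let $\zeta$ and $J$ be as in Proposition \ref{neutral}(1). The product of $J$ with a field in $P$ is affine on lines and tends to $0$ along rays on which $\chi$ decreases. Hence $J\perp P$.

Since $S_\zeta$ vanishes on $V$, formula \eqref{codazzi} shows that $\II_\zeta E\perp W_x$. Extend $x(w)$ to a local section $e$ of $x(\R^k)$ which lies in $E$ over $\Lambda$. Then $\nabla_\zeta e=S_\zeta(w)$ modulo $x(\R^k)$, and so
\[\langle\nabla_wJ,J\rangle=\langle\nabla_\zeta e,J\rangle=\langle\II_\zeta e,J\rangle=0 .\]
The same holds at every point of the flat. Thus $|J|$ is constant in the direction $w$, and $\chi(w)=0$. As $\chi$ was arbitrary, $w\in V$.

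(2) Let $\Pi$ be the orthogonal projection onto $E$. We have $\nabla_{X_u}\Pi=0$ on $\Lambda$. Differentiating this identity shows that the covariant $t$-derivative of $\nabla_{\zeta(tu)}\Pi$ is $[R(u,J),\Pi]$. Apply this to a section $e'$ of $E$ parallel along the orbit, and put $e=S_\zeta(u)$. By Lemma \ref{algebra} and \eqref{codazzi},
\[\frac{\nabla}{dt}\,\II_{\zeta(tu)}e'=R(u,J)e'=\tfrac12R(e',J)u=\tfrac12\II_{\hat e'}e .\]
If $\zeta$ is the horizontal lift of a vector of $E$, then $e=0$. This shows that all the fields $\II_{\hat e''}e'$, $e''\in E_x$, are parallel along the orbit. For general $\zeta$ we therefore get $\II_{\zeta(tu)}e'=\frac t2\II_{\hat e'}e+O(1)$. Comparison with \eqref{shear} gives
\[\II_{\hat e}e'=\tfrac12\II_{\hat e'}e .\]
Both sides vanish for $e\in x(V)$, so by linearity this holds for all $e,e'\in E_x$. Exchanging $e$ and $e'$, we find $\II_{\hat e}e'=0$. The curvature identities follow from \eqref{codazzi} and Lemma \ref{algebra}.

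(3) Let $\Omega$ be the curvature form of the connection $\Pi\nabla$ on $E$. By the Gauss equation, $\Omega(\zeta,\zeta')$ differs from $\Pi R(J_\zeta,J_{\zeta'})\Pi$ by terms bilinear in $\II_\zeta$ and $\II_{\zeta'}$. So $\Omega(X_u,\cdot)=0$ by (2). The Bianchi identity for $\Omega$ then shows that $\Omega(\zeta(tu),\zeta'(tu))$ is parallel in $t$. Taking $\zeta'=\hat e'$ and using \eqref{shear}, we obtain $\Omega(\hat e,\hat e')=0$ for every slope $e$, and hence for all $e,e'\in E_x$.

Thus $\langle R(a,b)b,a\rangle=0$ for $a,b\in E_x$. Since $E_x\subset P_x$, this holds whenever $a,b\in E_x\cup x(\R^k)$. By \eqref{semi}, the condition is linear in each of $a$ and $b$ separately. So $R(a,b)b=0$ on $E_x+x(\R^k)$. There $R(a,b)c$ is alternating, and it vanishes by the Bianchi identity.
\end{proof}

\subsection{Commuting vector fields}
Let $\hN\to N$ be the $O(j)\times O(m)$-bundle of points $z=(x;e_1,\dots,e_{j+m})$, where $e_1,\dots,e_j$ is an orthonormal basis of $x(V)$ and the other vectors form an orthonormal basis of $L_x$. Let $\hL$ be the part over $\Lambda$. It is locally a product of $\Lambda$ and the fiber, so functions vanishing on $\hL$ again vanish there to infinite order.

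For the rest of this section and in the next, $w=(u,p)$ denotes a vector of $\R^j\times\R^m$, and $e(w)=\sum w_ae_a$. Consider the vector field which moves the base point with velocity $e(w)$ and transports $x$ and all the $e_a$ in parallel. It is tangent to $\hN$ along $\hL$, because $E\subset P$ and $\II_{\hat e}=0$. Let $Y_w$ be its projection to $T\hN$, and let $\varphi_w$ be the time one map of $Y_w$, where defined. The maps $\varphi_u$, $u\in\R^j$, preserve $\hL$ and translate frames along the flats. The maps $\varphi_p$, $p\in\R^m$, need not preserve $\hL$.

For $\zeta\in T\hN$ define
\begin{gather*}
\theta(\zeta)=(\langle J_\zeta,e_a\rangle)_a\in\R^{j+m},\qquad
\omega(\zeta)=(\langle\nabla_\zeta e_b,e_a\rangle)_{a,b}\in\mathfrak{so}(j+m),\\
\sigma(\zeta)=\omega(\zeta)|_{\R^j},\qquad h(\zeta)=|J_\zeta-\Pi J_\zeta|^2+|S_\zeta|^2+|\omega(\zeta)|^2 .
\end{gather*}
We give $\hN$ the Riemannian metric $|\zeta|^2=|\theta(\zeta)|^2+h(\zeta)$, with distance $d$. Along $\hL$ we have $\theta(Y_w)=w$, and the kernel of $h$ consists of the vectors $Y_w$.

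\begin{proposition}\label{structure}
Along $\hL$, for $w,w'\in\R^{j+m}$ and $u\in\R^j$,
\begin{gather*}
[Y_w,Y_{w'}]=0,\qquad \mathcal L_{Y_w}\theta=\omega\,w,\qquad \mathcal L_{Y_w}\sigma=0,\\
\mathcal L_{Y_u}h=0,\qquad (\mathcal L_{Y_w}h)(Y_{w'},\cdot)=0 .
\end{gather*}
Moreover, $\sigma$ has constant rank on $\hL$. If two vector fields lie in $\ker\sigma$ along $\hL$, then so does their bracket.
\end{proposition}

\begin{proof}
The bracket $[Y_w,Y_{w'}]$ is vertical. It is given by the action of $R(e(w),e(w'))$ on $x$ and the $e_a$, so it vanishes by Proposition \ref{E}(3). This also gives the last displayed identity.

If $\zeta$ commutes with $Y_w$, then along $\hL$
\[\nabla_{Y_w}J_\zeta=\nabla_\zeta e(w),\qquad \nabla_{Y_w}S_\zeta=R(e(w),J_\zeta)x,\qquad \nabla_{Y_w}\nabla_\zeta e_b=R(e(w),J_\zeta)e_b .\]
The other identities follow from these formulas, Lemma \ref{slope}, Proposition \ref{E}(2), and the fact that $\nabla_\zeta e(u)\in E$.

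The rank of $\sigma$ is $\dim\mathfrak{so}(j)$ plus the rank of the map sending $\zeta\in\cT_x$ to the $L$-component of $S_\zeta|_V$. The latter rank is invariant by Lemma \ref{slope}, hence constant. If $\zeta,\zeta'$ lie in $\ker\sigma$ and $b\leq j$, then $\nabla_\zeta e_b=\nabla_{\zeta'}e_b=0$. So $\nabla_{[\zeta,\zeta']}e_b=-R(J_\zeta,J_{\zeta'})e_b$, which is orthogonal to $E$ by Lemma \ref{algebra}.
\end{proof}

The next lemma is the only place where the maximality of $k$ is used.

\begin{lemma}\label{width}
There are $\ell\geq1$ and $\delta_0>0$ such that no trajectory of a field $Y_p$, with $p\in\R^m$ and $|p|=1$, stays within $\delta_0$ of $\hL$ for time $\ell$.
\end{lemma}

\begin{proof}
Otherwise some $Y_p$ has a complete trajectory in $\hL$. Lift it to $\wM$. We obtain a geodesic $c$ with $c'\in L$, and frames $x(t)$ over $\Lambda$ which are parallel along $c$. Since $c'(t)\in P_{x(t)}$, the flats tangent to $x(t)$ vary with unit speed at every point. Hence they are parallel, and lie in one product $\R^k\times Q$. By Proposition \ref{E}(1), $c$ is not tangent to $\R^k$, so it projects onto a complete geodesic of $Q$. The union of the flats is then a $(k+1)$-flat with an admissible frame, a contradiction.
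\end{proof}

\section{Flat tubes}\label{s4}

Put $j_*=\dim O(j)$. In this section we show that, apart from the rotations of the frame, the action of $\R^j$ on $\hL$ has subpolynomial complexity.

\begin{theorem}\label{count}
Let $\kappa,\epsilon_0>0$. For all large $T$, the set $\hL$ can be covered by at most $T^{j_*+\kappa}$ sets such that $d(\varphi_uz,\varphi_uz')\leq\epsilon_0$ whenever $z,z'$ lie in the same set and $|u|\leq T$.
\end{theorem}

We choose four parameters in this order: $\lambda$ large, $\epsilon$ small, $\beta$ large and $\delta$ small. The letters $C,c,C_0,C_1,c_0$ denote positive constants independent of all four. A quantity is \emph{negligible} if it is $O(\delta^A)$ for every $A$, where the implied constant may depend on $\lambda,\epsilon,\beta$. We write $\equiv$ for equality up to a negligible error. Throughout,
\[1\leq T\leq\delta^{-\beta},\qquad \eta=\delta^{m+2},\]
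$\BB$ is the closed unit ball of $\R^m$, and $\cU(r)$ is the $r$-neighborhood of $\hL$ in $\hN$. By Lemma \ref{hull}, the identities of Proposition \ref{structure} hold on $\cU(4\sqrt\delta)$ up to negligible errors.

\subsection{Long trajectories}

\begin{lemma}\label{flow}
Let $w=(u,p)$ with $|u|\leq2T$ and $|p|\leq4\ell$. Suppose that $\varphi_{tw}z\in\cU(4\sqrt\delta)$ for $0\leq t\leq1$. Let $\zeta\in T_z\hN$ be a unit vector and $\zeta'=d\varphi_w\zeta$. Then, up to negligible errors,
\begin{equation}\label{evol}
\begin{gathered}
\sigma(\zeta')=\sigma(\zeta),\qquad C^{-1}h(\zeta)\leq h(\zeta')\leq Ch(\zeta),\\
\theta(\zeta')=\theta(\zeta)+\sigma(\zeta)u+O(h(\zeta)^{1/2}).
\end{gathered}
\end{equation}
In particular $|\zeta'|\leq CT$. The derivative of $\varphi_wz$ with respect to $w$, in a unit direction $w'$, is $\equiv Y_{w'}$.
\end{lemma}

\begin{proof}
Let $\zeta_t=d\varphi_{tw}\zeta$. Proposition \ref{structure} gives $\dot\theta=\sigma u+\omega p$, $\dot\sigma=0$ and $|\dot h|\leq C|p|h$ on $\zeta_t$. The errors are negligible as long as $|\zeta_t|\leq\delta^{-\beta-1}$. Integration gives \eqref{evol}, and thus $|\zeta_t|\leq CT$, so that bound never fails.

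The brackets of the fields $Y_w$ are negligible, and the derivative of the flow is $O(T)$. So the flow preserves $Y_{w'}$ up to a negligible error. The last assertion follows by variation of constants.
\end{proof}

\begin{lemma}\label{commute}
Let $\mathcal C\subset\{|u|\leq T,\ |p|\leq2\ell\}$ be convex, and let $\Theta:\mathcal C\to\hN$ be one of the maps $w\mapsto\varphi_wz$ and $(u,p)\mapsto\varphi_p\varphi_uz$. Suppose that all trajectories in the definition of $\Theta$ lie in $\cU(3\sqrt\delta)$. Then $\varphi_{w'-w}\Theta(w)\equiv\Theta(w')$ for all $w,w'\in\mathcal C$.
\end{lemma}

\begin{proof}
Put $v=w'-w$. By Lemma \ref{flow} and its proof, $d\Theta(v)\equiv Y_v$. Hence the curve $s\mapsto\varphi_{(t-s)v}\Theta(w+sv)$, $0\leq s\leq t$, has negligible speed, provided that the trajectories involved lie in $\cU(4\sqrt\delta)$. They then stay negligibly close to $\Theta(\mathcal C)$. By continuity the argument applies up to $t=1$.
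\end{proof}

\subsection{Tubes and their charts}

\begin{definition}
A \emph{tube} is a triple $(z,T,B)$ with $z\in\hN$ and $B\in GL(m,\R)$, such that $\|B\|\leq\ell$, $|\det B|\geq\delta^m$, and
\[\varphi_{(u,p)}z\in\cU(2\sqrt\delta)\qquad\text{for all }|u|\leq T,\ p\in B\BB .\]
The set of these points is the \emph{image} of the tube, $z$ is its \emph{center} and $T$ its \emph{length}.
\end{definition}

Let $D=\operatorname{diag}(I_j,B)$. Then $\|D\|\leq C$ and $\eta\|D^{-1}\|\leq C\delta^2$. We use the norm
\[\|\zeta\|_{T,B}=|D^{-1}\theta(\zeta)|+T\|D^{-1}\sigma(\zeta)\|+\eta^{-1}h(\zeta)^{1/2}\]
on $T\hN$, and denote its path metric by $d_{T,B}$.

\begin{lemma}\label{chart}
For every tube $(z,T,B)$ there is a smooth map $\Psi$ from the ball $\{\|y\|_{T,B}\leq c_0\}$ in $T_z\hN$ to $\hN$, given by a formula independent of $T$, with $\Psi(0)=z$ and the following properties.
\begin{enumerate}
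\item $C^{-1}\|\xi\|_{T,B}\leq\|d\Psi_y\xi\|_{T,B}\leq C\|\xi\|_{T,B}$.
\item For $|u|\leq T/2$, with $a(u)=\theta(y)+\sigma(y)u$,
\[d\big(\varphi_u\Psi(y),\ \varphi_{u+a(u)}z\big)\leq C\eta .\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first follow the proof of the Frobenius theorem. Extend $\ker\sigma$ from $\hL$ to a smooth bundle $\mathcal K$. Take coordinates centered at $z$, with uniform bounds, in which $\mathcal K_z$ is spanned by $\partial_1,\dots,\partial_r$. Let $Z_i$ be the section of $\mathcal K$ whose first $r$ components are those of $\partial_i$. The brackets $[Z_i,Z_l]$ have these components zero, and they lie in $\mathcal K$ along $\hL$. So they vanish on $\hL$ and are negligible near $z$.

For $y=(y',y'')$ with $y'\in\R^r$ and $|y|\leq C\eta$, let $\psi(y)$ be the image of $(0,y'')$ under the time one map of $\sum y_i'Z_i$. Then $d\psi_0$ is the identity, $\psi$ has bounded second derivatives, and $d\psi(\partial_i)\equiv Z_i$. Since $\sigma$ is uniformly injective transversally to $\mathcal K$, for unit $\xi$ we get
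\begin{equation}\label{frob}
\sigma(d\psi_y\xi)\equiv\sigma(\xi)+O(\eta\|\sigma(\xi)\|).
\end{equation}

Now write $y=Y_{\theta(y)}+y_0$, so that $|y_0|\leq C\eta\|y\|_{T,B}$. Define
\[\Psi(y)=\varphi_{\theta(y)}\psi(y_0).\]
Take $c_0=1/2$. As $\theta(y)$ is bounded, this trajectory stays within $C\eta$ of the image of the tube. If $\|\xi\|_{T,B}=1$, then $\|\sigma(\xi)\|\leq C/T$. Lemma \ref{flow} and \eqref{frob} give
\begin{equation}\label{dPsi}
\theta(d\Psi\xi)=\theta(\xi)+O(\eta),\qquad \sigma(d\Psi\xi)=\sigma(\xi)+O(\eta/T).
\end{equation}
They also show that $h(d\Psi\xi)$ is comparable to $h(\xi)$, up to a negligible error. Since $\eta\|D^{-1}\|\leq C\delta^2$, this proves (1).

For (2), consider the curve
\[b(s)=\varphi_{-sa(u)}\varphi_u\Psi(sy),\qquad 0\leq s\leq1 .\]
Suppose that the trajectories involved lie in $\cU(4\sqrt\delta)$. By \eqref{evol} and \eqref{dPsi}, the velocity of $\varphi_u\Psi(sy)$ has $\theta=a(u)+O(\eta)$ and $h^{1/2}=O(\eta)$. The map $\varphi_{-sa(u)}$ cancels the term $a(u)$, so $|b'(s)|\leq C\eta$. Hence $d(b(s),\varphi_uz)\leq C\eta$.

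Apply $\varphi_{sa(u)}$, which has bounded derivative. Since $|D^{-1}a(u)|\leq1/2$, the vector $u+sa(u)$ lies in the domain of the tube. Lemma \ref{commute} therefore gives
\[d\big(\varphi_u\Psi(sy),\varphi_{u+sa(u)}z\big)\leq C\eta .\]
These estimates, for all $|u|\leq T/2$, keep the trajectories within $C\eta$ of the image of the tube. By continuity in $s$ they hold up to $s=1$.
\end{proof}

We record three consequences, valid for $0<r\leq c$.
\begin{enumerate}
\item[(a)] The $d_{T,B}$-ball of radius $r$ about $z$ lies in $\Psi(\{\|y\|_{T,B}\leq C_0r\})$. This follows from (1) by lifting paths.
\item[(b)] For $\epsilon\leq r$, an $\epsilon$-separated subset of this ball has at most $(Cr/\epsilon)^{\dim\hN}$ elements, because $\Psi$ is $C$-Lipschitz.
\item[(c)] For $|u|\leq T/2$, the map $\varphi_u$ sends this ball into the $d_{T,B}$-ball of radius $Cr$ about $\varphi_uz$. Indeed, by (2) we may apply \eqref{evol} along paths in the ball.
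\end{enumerate}

\subsection{Widening a tube}
If $m=0$ this subsection is not needed, and all conditions on $B$ are empty.

\begin{lemma}\label{ellipsoid}
There is $c>0$ with the following property. For $q\in\R^m$ with $0<|q|\leq c$ there is an ellipsoid $\mathcal E=q_0+H\BB$ such that
\[|q_0|+\|H-I\|\leq|q|,\qquad \det H\geq1+c|q|,\]
and $\mathcal E\subset\BB\cup(q'+\BB)$ whenever $|q'-q|\leq c|q|$.
\end{lemma}

\begin{proof}
Let $s=|q|$ and $t_0=1/(2m)$. Consider the polynomial
\[G(t)=\tfrac15(t+1)(t-t_0)-\tfrac1{20m}=G_0+G_1t+G_2t^2 .\]
Put $q_0=G_1q$ and $H=(1+sG_0)I+s^{-1}G_2\,qq^{\mathsf T}$. Since $mG_0+G_2=1/20$, we have $\det H=1+s/20+O(s^2)$.

Let $\xi$ be a unit vector and $t=\langle\xi,q\rangle/s$. The radial function of $\mathcal E$ at $\xi$ is $1+sG(t)+O(s^2)$. If $c\leq t_0$, that of $\BB\cup(q'+\BB)$ is at least $1+s\max(0,t-t_0)-O(s^2)$. On $[-1,1]$ we have $G(t)\leq\max(0,t-t_0)-1/(20m)$. This gives the inclusion for small $s$.
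\end{proof}

Fix a left invariant Riemannian metric on the identity component of $GL(m,\R)$, and a maximal $\epsilon^2$-separated subset $\mathcal B$ containing $\delta I$. We say that a tube has \emph{level} $i\geq0$ if
\[B\in\mathcal B,\qquad \det B\geq\delta^m(1+\epsilon^2)^i,\qquad\text{and its image lies in }\cU(\sqrt\delta+i\delta).\]
As $\|B\|\leq\ell$, tubes of level $i$ exist only for
\[i\leq i_{\max}:=C\epsilon^{-2}\log(1/\delta).\]
Denote by $\theta^L,\sigma^L$ the $\R^m$-components of $\theta,\sigma$, and by $\sigma^V\in\mathfrak{so}(j)$ the other component of $\sigma$.

\begin{lemma}\label{widen}
There is $C_1$ such that the following holds. Let $T\geq\lambda$, and let $(z,T,B)$ and $(z',T,B)$ be tubes of level $i$. Suppose that, in the chart of the first tube,
\[z'=\Psi(y),\qquad \|y\|_{T/\lambda,B}\leq C_0\epsilon,\qquad \nu:=T\|B^{-1}\sigma^L(y)\|\geq C_1\epsilon .\]
Then there is a tube $(z^+,T/\lambda,B^+)$ of level $i+1$ with
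\[z^+=\varphi_{p_0}\varphi_{u_0}z,\qquad |B^{-1}p_0|\leq C\lambda\epsilon,\qquad \|B^{-1}B^+-I\|\leq\tfrac12,\]
where $u_0$ is $T/10$ times a coordinate vector of $\R^j$.
\end{lemma}

\begin{proof}
We have $\|y\|_{T,B}\leq C_0\lambda\epsilon$, which is as small as we wish. Put
\[q(u)=B^{-1}(\theta^L(y)+\sigma^L(y)u).\]
Since $|q(0)|\leq C_0\epsilon$, for $C_1$ large we can choose $u_0$ of the stated form such that
\[\epsilon\leq\frac{\nu}{20\sqrt j}\leq|q(u_0)|\leq C\lambda\epsilon .\]
Let $\mathcal E=q_0+H\BB$ be the ellipsoid of Lemma \ref{ellipsoid} for $q(u_0)$. If $|\tilde u-u_0|\leq2T/\lambda$, then $|q(\tilde u)-q(u_0)|\leq2\nu/\lambda$. For $\lambda$ large it follows that
\begin{equation}\label{union}
\mathcal E\subset\BB\cup(q(\tilde u)+\BB).
\end{equation}

Let $r=\sqrt\delta+i\delta$, and fix $u$ with $|u-u_0|\leq T/\lambda$. There is $\tilde u$ with $|\tilde u-u|\leq1$ such that $\tilde u+a(\tilde u)=(u,p)$, where $p=Bq(\tilde u)$. By Lemma \ref{chart}(2), the point $z_1=\varphi_{(u,p)}z$ is within $C\eta$ of $\varphi_{\tilde u}z'$. Using the second tube and Lemma \ref{commute}, we see that
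\[\varphi_{p'}z_1\in\cU(r+C\eta)\qquad\text{for all }p'\in B\BB .\]
Moreover $-p\in B\BB$ and $\varphi_{-p}z_1\equiv\varphi_uz$. Lemma \ref{commute}, applied at $z_1$ to the set $\{0\}\times B\BB$, gives $\varphi_{p+p'}\varphi_uz\equiv\varphi_{p'}z_1$. So
\[\varphi_{p''}\varphi_uz\in\cU(r+C\eta)\]
for all $p''\in p+B\BB$. The first tube gives the same conclusion for $p''\in B\BB$. By \eqref{union}, it holds for all $p''$ in the convex set $B\mathcal E$, which contains $0$.

Put $p_0=Bq_0$. Choose $B^+\in\mathcal B$ within $\epsilon^2$ of $(1-C\epsilon^2)BH$, with $C$ so large that $B^+\BB\subset BH\BB$. Since $\det H\geq1+c\epsilon$, we have $\det B^+\geq(1+\epsilon^2)\det B$. Apply Lemma \ref{commute} to the map $(u,p'')\mapsto\varphi_{p''}\varphi_uz$ on $\{|u-u_0|\leq T/\lambda\}\times B\mathcal E$. It shows that
\[\varphi_{(u',p')}z^+\in\cU(r+\delta)\qquad\text{for }|u'|\leq T/\lambda,\ p'\in B^+\BB .\]
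Finally, Lemma \ref{width} gives $\|B^+\|\leq\ell$.
\end{proof}

\subsection{Counting tubes}
Call two tubes $(z,T,B)$ and $(z',T,B')$ \emph{separated} if $B\neq B'$ or $d_{T,B}(z,z')>\epsilon$. Let $\mathfrak n(T,i)$ be the largest size of a family of pairwise separated tubes of length $T$ and level $i$.

\begin{proposition}\label{recursion}
There is $C_*\geq1$, depending only on $\lambda$ and $\epsilon$, such that for $T\geq\lambda$,
\[\mathfrak n(T,i)\leq C\lambda^{j_*}\,\mathfrak n(T/\lambda,i)+C_*\,\mathfrak n(T/\lambda,i+1).\]
\end{proposition}

\begin{proof}
Take a separated family of length $T$ and level $i$. Shorten its tubes to length $T/\lambda$, and choose a maximal subfamily which is still separated. Call its members \emph{leaders}. There are at most $\mathfrak n(T/\lambda,i)$ of them. Assign each tube to a leader from which it is not separated after shortening. This divides the family into \emph{clusters}.

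By (a), the centers in a cluster have the form $\Psi(y)$ with $\|y\|_{T/\lambda,B}\leq C_0\epsilon$, in the chart of the leader. These vectors $y$ are $c\epsilon$-separated in the norm $\|\cdot\|_{T,B}$, and in that norm they are bounded by $C_0\lambda\epsilon$. So the size of every cluster is bounded in terms of $\lambda$.

Suppose that all members of a cluster satisfy $T\|B^{-1}\sigma^L(y)\|<C_1\epsilon$. Divide them into $C\lambda^{j_*}$ classes, on each of which $T\sigma^V(y)\in\mathfrak{so}(j)$ varies by at most $\epsilon$. Each class has diameter at most $C\epsilon$ for $\|\cdot\|_{T,B}$, so it has at most $C$ members. Such clusters account for the first term.

For every other cluster, Lemma \ref{widen} produces from the leader a tube of length $T/\lambda$ and level $i+1$. Choose a maximal separated subfamily of these new tubes. It remains to bound, in terms of $\lambda$ and $\epsilon$, the number of leaders whose new tubes are not separated from a given tube.

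These new tubes share the same $B^+$. So there are boundedly many possibilities for $B$ and $u_0$, and we may fix both. The centers $z^+$ are within $2\epsilon$ of each other for $d_{T/\lambda,B^+}$, hence within $C\lambda\epsilon$ for $d_{T,B}$. By the bound on $p_0$, the same is true of the points $\varphi_{u_0}z$. Each of these is the center of a tube $(\varphi_{u_0}z,T/2,B)$, by Lemma \ref{commute}. Apply (c) to one such tube, with $u=-u_0$. We find that the centers $z$ of the leaders are within $C\lambda\epsilon$ of each other for $d_{T,B}$. They are $\epsilon$-separated, so (b) bounds their number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
The matrices $B$ of tubes lie within distance $C\log(1/\delta)$ of the identity, so for small $\delta$ at most $\delta^{-C}$ elements of $\mathcal B$ occur. Also $\|\cdot\|_{1,B}\leq\delta^{-C}|\cdot|$. Hence $\mathfrak n(1,i)\leq\delta^{-C}$.

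Let $T=\lambda^s$ with $s$ an integer, and apply Proposition \ref{recursion} $s$ times. There are $2^s$ terms. In each nonzero term the factor $C_*$ occurs at most $i_{\max}$ times. Therefore
\[\mathfrak n(T,0)\leq\delta^{-C}\,C_*^{\,i_{\max}}\,(2C\lambda^{j_*})^s\leq\delta^{-C_{**}}\,T^{j_*+\kappa/4},\]
provided that $\lambda^{\kappa/4}\geq2C$. The exponent $C_{**}$ depends on $\lambda$ and $\epsilon$, but not on $\beta$. Choose $\beta\geq4C_{**}/\kappa$ and $\delta=T^{-1/\beta}$. Then $\mathfrak n(T,0)\leq T^{j_*+\kappa/2}$ for large $s$.

If $z\in\hL$ and $|p|\leq\delta$, then $\varphi_p\varphi_uz\in\cU(C\delta)$ for all $u$. By Lemma \ref{commute}, $(z,T,\delta I)$ is a tube of level $0$. A maximal separated family of these tubes covers $\hL$ by at most $T^{j_*+\kappa/2}$ balls of $d_{T,\delta I}$-radius $\epsilon$. By (c), for $|u|\leq T/2$ the image of each ball under $\varphi_u$ has $d$-diameter at most $C\epsilon\leq\epsilon_0$. For an arbitrary large length, apply this to the least power of $\lambda$ exceeding twice that length.
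\end{proof}

\section{Proof of main theorems}\label{s5}

All three theorems follow from the next statement about the minimal set $\Lambda$.

\begin{theorem}\label{closing}
The group $\Gamma$ contains $\Z^j$. If it does not contain $\Z^{j+1}$, then $j=k$ and every flat of $\Lambda$ is parallel to a closed flat.
\end{theorem}

Since $\Gamma$ contains $\Z$, there is nothing to prove when $j=0$. Assume that $j\geq1$.

\subsection{Almost periods}
Fix $x\in\Lambda$, lift its flat to $\wM$, and let $f:\R^j\to\wM$ be the restriction of the lift to $V\cong\R^j$. Put $\kappa=1/(4(1+j_*+n))$. For large $t$, let $G_t$ be the set of $\gamma\in\Gamma$ for which there is an isometry $\alpha$ of $\R^j$ such that
\begin{gather*}
|\alpha(0)|\leq4t,\qquad \|d\alpha-I\|\leq t^{-\kappa},\\
d(\gamma f(u),f(\alpha u))\leq t^{-\kappa}\quad\text{for }|u|\leq t^2 .
\end{gather*}
This set is finite. Let $A_t$ be the group it generates.

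\begin{lemma}\label{abelian}
For large $t$, the set $G_t\cup G_{2t}$ generates an abelian group.
\end{lemma}

\begin{proof}
Let $\alpha,\alpha'$ be isometries of $\R^j$ whose linear parts are within $r,r'$ of $I$. Their commutator has linear part within $2rr'$ of $I$, and it moves $0$ by at most $r|\alpha'(0)|+r'|\alpha(0)|$.

Fix an integer $s>1+1/\kappa$. An iterated commutator of $s$ isometries associated with elements of $G_t\cup G_{2t}$ then moves $0$ by $O(t^{1-(s-1)\kappa})=o(1)$. It is a word of bounded length, and its subwords move $0$ by $O(t)$. So the corresponding commutator in $\Gamma$ moves $f(0)$ by $o(1)+O(t^{-\kappa})$. For large $t$ it is trivial. The group is therefore nilpotent, and hence abelian.
\end{proof}

\begin{lemma}\label{pigeon}
For large $t$, every finite set $\Sigma\subset\{|v|\leq2t\}\subset\R^j$ has a subset $\Sigma'$ with $|\Sigma'|\geq t^{-1/2}|\Sigma|$ and the following property. For all $v,v'\in\Sigma'$ there is $\gamma\in G_t$ with $d(\gamma f(v),f(v'))\leq t^{-\kappa}$.
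\end{lemma}

\begin{proof}
Let $T=t^4$, and let $\epsilon_0<1$ be much smaller than the injectivity radius of $M$. Theorem \ref{count} covers $\hL$ by at most $T^{j_*}t^\kappa$ sets. For $v\in\Sigma$ and $\rho\in O(j)$, choose $z(v,\rho)\in\hL$ over $v\cdot x$ whose frame in $V$ is the standard one rotated by $\rho$. The base point of $\varphi_uz(v,\rho)$ lifts to $f(v+\rho u)$.

If $z(v,\rho)$ and $z(v,\rho')$ lie in the same set of the cover, these lifts stay $\epsilon_0$-close for $|u|\leq T$. So $\|\rho-\rho'\|\leq1/T$. Thus for each $v$, at least $cT^{j_*}$ sets of the cover contain a point $z(v,\rho)$. Consequently one set contains points $z(v,\rho_v)$ for at least $ct^{-\kappa}|\Sigma|$ values of $v$.

At the cost of a further factor $Ct^{(j_*+n)\kappa}$, we may assume that the $\rho_v$ are within $t^{-\kappa}$ of each other, and that the projections of the $f(v)$ to $M$ are within $t^{-\kappa}/2$ of each other. The remaining set $\Sigma'$ has the required size.

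For $v,v'\in\Sigma'$, take $\gamma$ with $d(\gamma f(v),f(v'))\leq t^{-\kappa}/2$. The convex function
\[u\longmapsto d\big(\gamma f(v+\rho_vu),\ f(v'+\rho_{v'}u)\big)\]
is at most $1$ for $|u|\leq t^4$. Hence it is at most $t^{-\kappa}$ for $|u|\leq2t^2$. So $\gamma\in G_t$, with $\alpha(v+\rho_vu)=v'+\rho_{v'}u$.
\end{proof}

\subsection{Proof of Theorem \ref{closing}}
Apply Lemma \ref{pigeon} to the integer points of the ball of radius $t$. It gives at least $ct^{j-1/2}$ distinct elements of $A_t$ with translation length at most $5t$. An abelian subgroup of rank $r$ acts on an $r$-flat as a lattice whose nonzero vectors are no shorter than the injectivity radius of $M$. It therefore has at most $Ct^r$ such elements. So $A_t$ has rank at least $j$ for large $t$, which proves the first assertion.

Suppose now that $\Gamma$ does not contain $\Z^{j+1}$. By Lemma \ref{abelian}, the groups $A_t$ and $A_{2t}$ have rank $j$ and are commensurable. Fix a large $t_0$, let $A=A_{t_0}$, and let $F_A$ be a $j$-flat translated by $A$. We claim that $f(\R^j)$ is parallel to $F_A$.

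For $t=2^lt_0$, the group $A_t$ is commensurable with $A$. By Lemma \ref{bounded}(1) it preserves a flat within Hausdorff distance $D_0$ of $F_A$. So its elements change the distance to $F_A$ by at most $2D_0$.

The function $b(u)=d(f(u),F_A)$ is convex and $1$-Lipschitz. Suppose that it is not constant. Then there are a unit vector $u_*$ and $c\in(0,1)$ such that $b(tu_*)-b(0)\geq2ct$ for large $t$. On the ball of radius $ct$ about $tu_*$ we have $b-b(0)\geq ct$. By convexity, the radial derivative of $b$ is at least $c/2$ there.

Let $\Sigma$ be the set of integer points in the concentric ball of half the radius, and take $\Sigma'$ from Lemma \ref{pigeon}. The balls of radius $1/2$ about the points of $\Sigma'$ have disjoint interiors, and $b$ varies by at most $2D_0+2$ on their union. This union meets each ray from $0$ in a set of bounded length, so its volume is $O(t^{j-1})$. But $|\Sigma'|$ is at least a constant times $t^{j-1/2}$. This contradiction shows that $b$ is constant, which proves the claim.

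The frame $x$ was arbitrary. Hence the set $\widetilde\Lambda$ of lifted frames is the union of countably many closed sets
\[\widetilde\Lambda_A=\{x\in\widetilde\Lambda:\ \text{the $j$-flat tangent to $x(V)$ is parallel to }F_A\},\]
where $A$ runs over the subgroups isomorphic to $\Z^j$. By the Baire theorem, some $\widetilde\Lambda_A$ contains a nonempty bounded open subset $U$ of $\widetilde\Lambda$.

Take $x\in U$. By minimality, the set of $w\in\R^k$ with $w\cdot x\in\Gamma U$ is relatively dense in $\R^k$. If $w\cdot x\in\gamma U$, then both $F_A$ and $\gamma F_A$ are parallel to the flat tangent to $(w\cdot x)(V)$. By Lemma \ref{bounded}(2), $\gamma F_A$ lies within $D_0$ of $F_A$. The base point of $w\cdot x$ is at uniformly bounded distance from $\gamma F_A$, because $U$ is bounded. Therefore the whole $k$-flat of $x$ lies in a bounded neighborhood of the $j$-flat $F_A$. This forces $j=k$, and the claim above gives the last assertion. \qed

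\subsection{Proof of Theorems \ref{Main}, \ref{Ricci} and \ref{geodesic}}
Denote by $k_0$ the dimension of the given flat or geodesic. Choose a frame tangent to it, and a minimal set $\Lambda_0$ in the orbit closure of this frame. Let $k\geq k_0$, $\Lambda$ and $j$ be as in Section \ref{s3}. By Theorem \ref{closing}, $\Gamma$ contains a free abelian group of rank $\min(k,j+1)$.

In Theorem \ref{Main} we have $k_0<n$. Proposition \ref{neutral}(2) gives
\[\min(k,j+1)\geq\min(k_0,\,2k_0-n+1)=2k_0-n+1 .\]
The flat torus theorem provides the closed flat.

In Theorem \ref{Ricci}, the vanishing of the Ricci curvature passes to $\Lambda_0$ by continuity, and to $\Lambda$ by admissibility. Proposition \ref{neutral}(4) gives $j\geq q$, so the rank is at least $\min(k_0,q+1)$.

In Theorem \ref{geodesic} we have $k_0=1$, and $\Lambda_0$ is the orbit closure of the geodesic. Again $j\geq1$. As $\Gamma$ does not contain $\Z^2$, Theorem \ref{closing} gives $j=k=1$. Thus $\Lambda=\Lambda_0$, and the geodesic is parallel to a closed one. \qed

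\end{document}
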